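\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\textrm{II}_{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{On approximating $\II$-factors by strongly $1$-bounded subfactors}
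\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $\II$-factor $M$ with separable predual is generated by an increasing sequence of strongly $1$-bounded subfactors, along which the $1$-bounded entropy grows by arbitrarily small steps. In particular, every number between $0$ and $h(M)$ is the entropy of a subfactor in the presence of $M$. We also find the exact cost of approximation: if a tuple generates a diffuse algebra, then its free entropy dimension is one plus the growth rate, against $\log(1/\eps)$, of the least entropy of a subfactor containing it up to $\eps$. The first result is a counterpart of Lindenstrauss's structure theorem for systems of mean dimension zero, and it fails for the $W^{*}$-bundles constructed by Hayes.
\end{abstract}
\maketitle

\section{Introduction}

The $1$-bounded entropy $h(M)$ of a tracial von Neumann algebra, implicit in work of Jung \cite{Jung07} and defined by Hayes \cite{Hayes18}, counts the matrix models of $M$ up to unitary conjugation. Unlike Voiculescu's free entropy dimension $\delta_{0}$ \cite{Voi96}, it does not depend on a choice of generators. One calls $M$ \emph{strongly $1$-bounded} if $h(M)<+\infty$. The standard examples owe this property to some special structure, such as a Cartan subalgebra, a tensor decomposition or central sequences \cite{Jung07,Hayes18}, Property (T) \cite{HJKET}, or the vanishing of a first cohomology group \cite{Shl21,HJKEC}. Free group factors have infinite entropy.

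In \cite{Hayes26}, Hayes compares $h$ with the entropy of group actions and introduces an analogue $\delta_{MD}$ of mean dimension. He constructs $W^{*}$-bundles with $\delta_{MD}=+\infty$, which are therefore not finitely generated, and shows that a tracial von Neumann algebra with $\delta_{MD}>1$ would give a negative answer to the generator problem. That problem has since been answered affirmatively by OpenAI \cite{OAIG}. Hence $\delta_{MD}\leq 1$ for every $\II$-factor. As the $1$ only accounts for unitary conjugation, every factor behaves like a system of mean dimension zero.

In dynamics, the vanishing of mean dimension has a structural cause. A measure-preserving action is exhausted by the factors that its finite partitions generate, and these have finite entropy. Lindenstrauss \cite{Lin} proved that a minimal homeomorphism has mean dimension zero exactly when it is an inverse limit of systems of finite entropy. For von Neumann algebras there is no evident substitute for a finite partition, since three projections can already generate an algebra of infinite entropy. The generator theorem does not supply one either. It yields generators with $\delta_{0}$ close to $1$ \cite[Section 5.1]{Hayes26}, which slows the divergence of the entropy at small scales but does not stop it. We prove that the structure theorem is nevertheless true for all factors.

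\begin{thm}\label{thm:main}
Every $\II$-factor with separable predual is generated by an increasing sequence of irreducible, strongly $1$-bounded subfactors.
\end{thm}

The proof works over any irreducible subfactor, and it adds entropy in amounts as small as we please. We write $h(N:Q)$ for the entropy of $N$ in the presence of $Q$.

\begin{thm}\label{thm:steps}
Let $M$ be a $\II$-factor with separable predual.
\begin{enumerate}[(i)]
\item For every irreducible subfactor $P\leq M$ and $\kappa>0$ there are subfactors $P=N_{0}\leq N_{1}\leq\cdots$ which generate $M$ and satisfy
\[h(N_{j+1}:Q)\leq h(N_{j}:Q)+\kappa\]
for all $j$ and every tracial von Neumann algebra $Q\geq N_{j+1}$.
\item There is an increasing family $(M_{t})_{0\leq t<h(M)}$ of irreducible subfactors with $h(M_{t}:M)=t$.
\end{enumerate}
\end{thm}

Suppose that $h(M)>0$ and that $P$ is hyperfinite. Then $0<h(N_{j})<+\infty$ for large $j$, so these $N_{j}$ have trivial fundamental group, by the formula $h(pNp)=\tau(p)^{-2}h(N)$ (see \cite[Section 2]{HJKEPT}). Thus every factor of positive entropy is an inductive limit of factors with trivial fundamental group.

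Next we determine how much entropy an approximation costs. For a finite self-adjoint tuple $x$ in $M$, let
\[\mathcal R_{x}(\eps)=\inf h(N:M),\]
where $N$ ranges over the irreducible subfactors of $M$ that contain each $x_{i}$ up to $\eps$ in operator norm.

\begin{thm}\label{thm:rate}
Let $x=(x_{1},\dots,x_{r})$ be self-adjoint contractions in a $\II$-factor $M$ with separable predual.
\begin{enumerate}[(i)]
\item For every $\eps>0$, some irreducible subfactor $N$ contains each $x_{i}$ up to $\eps$ in operator norm and has
\[h(N)\leq (r-1+o(1))\log(1/\eps)\quad\text{as }\eps\to0.\]
The term $o(1)$ depends only on $r$ and $\eps$.
\item If $W^{*}(x)$ is diffuse, then
\[\delta_{0}(x:M)=1+\limsup_{\eps\to 0}\frac{\mathcal R_{x}(\eps)}{\log(1/\eps)}.\]
The same formula holds if distance is measured in $\|\cdot\|_{2}$.
\end{enumerate}
\end{thm}

Applying (ii) to free semicircular elements shows that the constant $r-1$ in (i) is optimal. Part (ii) is a source coding theorem. It identifies $\delta_{0}-1$ as a rate-distortion dimension (compare \cite{KD,LT}) in which the codes are subfactors and the rate is $1$-bounded entropy. All three theorems are of interest when $M$ is Connes embeddable, as otherwise $h(M)=-\infty$.

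\subsection*{Relation to the generator problem for $W^{*}$-bundles}
By \cite[Sections 3.1 and 4.2]{Hayes26}, a tracially complete $C^{*}$-algebra which is generated by an increasing sequence of subalgebras of finite entropy has $\delta_{MD}\leq1$. So Theorem \ref{thm:main} is false for the bundles of \cite{Hayes26}, although it holds in each of their fibers. For factors it gives $\delta_{MD}\leq 1$ without appeal to the generator theorem, and it shows that no modification of $\delta_{MD}$ can do better. Namely, an invariant of inclusions which is continuous along increasing unions, and at most $1$ on strongly $1$-bounded subfactors, is at most $1$ on every $\II$-factor with separable predual. We do not address whether $\delta_{MD}\leq1$ implies such an approximation for bundles.

\subsection*{Discussion of methods}
Our substitute for a finite partition is a system of polynomial equations with coefficients in $P$. Measure the unknowns and the equations by von Neumann dimension, and call the difference $\eta$ the \emph{excess}. If the Jacobian is surjective, then a solution gains entropy at rate $O(\eta)$ as the scale shrinks. This covering argument comes from \cite{Jung16,Shl21,HJKEC}, and Section \ref{sec:systems} gives the quantitative form we need. The task is to perturb a given tuple so that it solves systems of smaller and smaller excess.

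New equations are imposed by prescribing the values of long words. For this we use the trace-preserving flows and small cocycles from OpenAI's isomorphism of the free group factors \cite{OAIF}, which build on \cite{Voi02}. Perturbing relative to an irreducible subfactor is the point of view of \cite{OAIG}, and the free letters come from Popa's theorem \cite{Popa95,Popa14}.

The main difficulty is to keep the old equations. Newton's method does not apply, because the Jacobian is surjective on the coarse bimodule, while the error lies in $L^{2}(M)$. We get around this by solving the equations only \emph{up to small rank}. A positive error $\rho$ equals the small rank element $k\rho^{1/2}e\rho^{1/2}$, where $e$ is a free projection of trace $1/k$, plus a fluctuation. The fluctuation does lie in a coarse bimodule, so it can be removed. This recalls the role of oscillations in Nash's embedding theorem \cite{Nash}. The small rank remainder is then described by a few new unknowns. Each round divides the excess by any constant we choose, and raises the complexity to a \emph{fixed} power. This makes the entropy costs of the rounds summable.

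\section{Preliminaries}

\subsection{Notation}
Throughout, $M$ is a $\II$-factor with separable predual, $P\leq M$ is a subfactor with $P'\cap M=\bC1$, and $\omega$ is a free ultrafilter on $\bN$. Every von Neumann algebra between $P$ and $M$ is again an irreducible subfactor. The letter $C$ denotes an absolute constant which may change from line to line. For a finite tuple $a$ we put
\[\|a\|=\max_{i}\|a_{i}\|,\qquad \|a\|_{2}^{2}=\sum_{i}\|a_{i}\|_{2}^{2},\qquad \|a\|_{1}=\sum_{i}\|a_{i}\|_{1}.\]
Traces are normalized, and $\rk(a)$ is the trace of the support of $a$.

For a tracial von Neumann algebra $Q$, set $Q^{e}=Q\overline{\otimes}Q^{op}$ and $(a\otimes b)\#x=axb$. On square matrices over $Q^{e}$, we let $\Tr$ be the sum of the traces of the diagonal entries. The map $a\otimes b\mapsto b^{*}\otimes a^{*}$ extends to a conjugate-linear $*$-automorphism of $Q^{e}$. A matrix is \emph{real} if this map fixes its entries. Real matrices send self-adjoint tuples to self-adjoint tuples under $\#$.

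\subsection{Free independence}
A \emph{free Haar family over $Q$} consists of Haar unitaries which are $*$-free from each other and from $Q$. Multiplying its members by unitaries of $Q$ gives another such family.

\begin{thm}[Popa \cite{Popa81,Popa95,Popa14}]\label{thm:popa}
The factor $M$ has an irreducible hyperfinite subfactor. For every irreducible $P\leq M$ and every $Q\leq M^{\omega}$ with separable predual, $P^{\omega}$ contains a Haar unitary free from $Q$.
\end{thm}

By iteration, $P^{\omega}$ contains free Haar families over $Q$ of any finite size. The theorem also applies to $pPp\leq pMp$ for a nonzero projection $p\in P$. We will use the following standard estimates (compare \cite{RX}).

\begin{lem}\label{lem:free}
\begin{enumerate}[(i)]
\item If $z_{1},\dots,z_{n}$ are free, self-adjoint and of trace zero, then $\|\sum z_{l}\|\leq 2(\sum\|z_{l}\|^{2})^{1/2}$.
\item If $s=s^{*}$ has trace zero and is free from $Q$, then $\xi\mapsto\xi\#s$ extends to $Q^{e}$, and $\|\xi\#s\|\leq 2\|\xi\|\|s\|$.
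\item Let $(w_{l})$ be a free Haar family over $Q$. On $L^{2}(W^{*}(Q,w))$ there are mutually orthogonal projections $E_{l}^{\pm}$ and decompositions $w_{l}=a_{l}+b_{l}^{*}$ so that for $x\in Q$,
\[a_{l}^{*}xa_{l'}=\delta_{ll'}\tau(x)(1-E_{l}^{-}),\qquad b_{l}^{*}xb_{l'}=\delta_{ll'}\tau(x)(1-E_{l}^{+}).\]
\end{enumerate}
\end{lem}

\begin{proof}
We decompose the $L^{2}$-space of a free product into reduced words.

(i): Let $E_{l}$ project onto the words beginning in $W^{*}(z_{l})$. The $E_{l}$ are orthogonal, and $z_{l}=E_{l}z_{l}+(1-E_{l})z_{l}E_{l}$. Sum the two terms separately.

(ii): Similarly $s=Es+(1-E)sE$, where $ExE=\tau(x)E$ for $x\in Q$. For $\xi=\sum x_{i}\otimes y_{i}$,
\[\Big\|\sum_{i}x_{i}Esy_{i}\Big\|^{2}\leq\|s\|^{2}\Big\|\sum_{i,j}\tau(x_{i}^{*}x_{j})y_{i}^{*}y_{j}\Big\|=\|s\|^{2}\|(\tau\otimes\id)(\xi\xi^{*})\|\leq \|s\|^{2}\|\xi\|^{2}.\]
The other term is symmetric. Since $\|\xi\#s\|_{2}=\|\xi\|_{2}\|s\|_{2}$, Kaplansky density gives the extension.

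(iii): Let $E_{l}^{+}$ and $E_{l}^{-}$ project onto the words beginning with a positive, respectively negative, power of $w_{l}$. Put $a_{l}=E_{l}^{+}w_{l}=w_{l}(1-E_{l}^{-})$ and $b_{l}=E_{l}^{-}w_{l}^{*}=w_{l}^{*}(1-E_{l}^{+})$. Any two $E,E'$ of these projections satisfy $ExE'=\tau(x)EE'$ for $x\in Q$.
\end{proof}

\subsection{Microstates and $1$-bounded entropy}
Let $a$ be a finite tuple in $Q$ and $\cO$ a weak$^{*}$-neighborhood of its law. Then $\Gamma^{(k)}(\cO)$ is the set of tuples $A$ in $\bM_{k}(\bC)$ with $\|A_{i}\|\leq\|a_{i}\|$ and law in $\cO$. We let $K_{\eps}(\Omega)$ be the least number of sets of $\|\cdot\|_{2}$-diameter at most $\eps$ which cover $\Omega$. For $K_{\eps}^{orb}(\Omega)$ we only ask that their unitary conjugates cover $\Omega$. For $N\leq Q$,
\[h(N:Q)=\sup_{a,\eps}\inf_{z,\cO}\limsup_{k\to\infty}\frac{1}{k^{2}}\log K_{\eps}^{orb}\big(\{A:(A,Z)\in\Gamma^{(k)}(\cO)\text{ for some }Z\}\big).\]
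Here $a$ ranges over the finite tuples from a generating set of $N$, $z$ over the finite tuples in $Q$, and $\cO$ over the neighborhoods of the law of $(a,z)$. The following facts are in \cite{Hayes18} and \cite[Section 2]{HJKEPT}.
\begin{itemize}
\item The value does not depend on the generating set. It increases with $N$ and is at most $h(N):=h(N:N)$.
\item It is at most $0$ if $N$ is hyperfinite. It is at least $0$ if $Q$ is Connes embeddable, and $-\infty$ otherwise.
\item If $N$ is generated by a chain of diffuse subalgebras $N_{\alpha}$, then $h(N:Q)=\sup_{\alpha}h(N_{\alpha}:Q)$.
\end{itemize}

\begin{defn}
For a finite tuple $a$ in $Q$ and a von Neumann subalgebra $N\leq Q$, set
\[H_{\eps}(a|N:Q)=\inf_{b,z,\cO}\limsup_{k\to\infty}\frac{1}{k^{2}}\log\sup_{B}K_{\eps}\big(\{A:(A,B,Z)\in\Gamma^{(k)}(\cO)\text{ for some }Z\}\big),\]
where $b$ and $z$ are finite tuples in $N$ and $Q$, and $\cO$ is a neighborhood of the law of $(a,b,z)$. We call the sets being covered \emph{fibers}.
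\end{defn}

In Jung's formulation \cite{Jung03}, $\delta_{0}(x:Q)=\limsup_{\eps\to0}H_{\eps}(x|\bC:Q)/\log(1/\eps)$. We write $H_{\eps}(a)$ for $H_{\eps}(a|P:Q)$ when $P$ and $Q$ are understood. This quantity decreases if we increase $\eps$ or pass to a subtuple, and $H_{\eps+2\gamma}(a)\leq H_{\eps}(a')$ if $\|a-a'\|_{2}<\gamma$.

\begin{lem}\label{lem:chain}
If $N=W^{*}(P,S)\leq Q$, then $h(N:Q)\leq h(P:Q)+\sup_{a,\eps}H_{\eps}(a|P:Q)$, where $a$ ranges over the finite tuples from $S$.
\end{lem}

\begin{proof}
Fix $a$, $\eps$ and a finite tuple $b_{0}$ in $P$. Take $b\supseteq b_{0}$, $z$, $\cO$ as in the definition of $H_{\eps}(a)$. There is a $\theta<\eps$ so that, for all small enough $\cO'$, changing the $B$-part of a point of $\Gamma^{(k)}(\cO')$ by at most $\theta$, within the norm bounds, gives a point of $\Gamma^{(k)}(\cO)$. Cover the $B$-parts of $\Gamma^{(k)}(\cO')$ up to conjugation by sets of diameter $\theta$. Choose a point $B$ in each set, and cover the fiber of $\Gamma^{(k)}(\cO)$ over $B$ by sets of diameter $\eps$. The products cover the $(A,B_{0})$-parts of $\Gamma^{(k)}(\cO')$ up to conjugation, and have diameter at most $2\eps$.
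\end{proof}

In estimates of $H$ the scales are fixed first, and $\cO$ is then taken as small as needed. We may therefore assume that microstates for self-adjoints, projections, and unitaries of corners are exactly of that kind. The correction is uniformly small in $\|\cdot\|_{2}$, the correction of $B$ can be made to depend only on $B$, and our estimates leave room for it.

A set of diameter $\rho\geq\eps$ in a real Euclidean space of dimension $D$ satisfies the \emph{volume bound} $K_{\eps}\leq(C\rho/\eps)^{D}$. The same holds for tuples of unitaries in corners of $\bM_{k}(\bC)$, with $D$ the sum of the squares of the sizes of the corners. Indeed, we may write $U=e^{\ii Y}U_{0}$ with $\|Y\|_{2}\leq\frac{\pi}{2}\|U-U_{0}\|_{2}$, and $Y\mapsto e^{\ii Y}U_{0}$ is a $\|\cdot\|_{2}$-contraction. Finally, by Szarek \cite{Sza82,Sza98}, the group $\cU(k)$ has an operator norm $\eps$-net of size $(C/\eps)^{k^{2}}$, and its $\|\cdot\|_{2}$-balls of radius $\eps$ have Haar measure at most $(C\eps)^{k^{2}}$.

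\section{Systems of equations and the entropy of their solutions}\label{sec:systems}

\begin{defn}
A \emph{system} $F$ over $P$ consists of finite families $(p_{i})_{i\in I}$, $(q_{j})_{j\in J}$ of projections in $P$, and expressions $F_{j}=\Re(q_{j}f_{j}q_{j})$. Each $f_{j}$ is a finite sum of monomials $\lambda b_{0}Z_{1}b_{1}\cdots Z_{\ell}b_{\ell}$, where $\lambda\in\bC$, the \emph{coefficients} $b_{t}$ are contractions in $P$, and each $Z_{t}$ is an unknown $X_{i}$ or its adjoint.
\begin{itemize}
\item The \emph{size} of $F$ is $|I|+|J|+\sum|\lambda|(1+\ell)^{2}$, the sum being over all monomials.
\item The \emph{dimension} of $X_{i}$ is $\tau(p_{i})^{2}$, and the \emph{excess} of $F$ is $\sum_{i}\tau(p_{i})^{2}-\sum_{j}\tau(q_{j})^{2}$.
\item A \emph{point} in $Q\geq P$ is a tuple $u$ with $u_{i}\in\cU(p_{i}Qp_{i})$.
\end{itemize}
Systems over $P^{\omega}$ or $M^{\omega}$ are defined by allowing coefficients there. The $p_{i},q_{j}$ always lie in $P$.
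\end{defn}

Let $\bp,\bq$ be the diagonal matrices with entries $p_{i}\otimes p_{i}$ and $q_{j}\otimes q_{j}$. For self-adjoint $y_{i}\in p_{i}Qp_{i}$, the product rule gives $\frac{d}{dt}\big|_{t=0}F(e^{\ii ty}u)=\partial F(u)\#y$, where the \emph{Jacobian} $\partial F(u)=\bq\,\partial F(u)\,\bp$ is a real $J\times I$ matrix over $Q^{e}$. We say that $T=\bq T$ has \emph{gap} $\gamma$ if $TT^{*}\geq\gamma^{2}\bq$.

Suppose that $F$ has size at most $\Lambda$. Estimating each monomial gives $\sum_{j}\|F_{j}(u)\|\leq\Lambda$, $\|\partial F(u)\|\leq\Lambda$, and
\begin{equation}\label{eq:lip}
\sum_{j}\|F_{j}(u)-F_{j}(u')\|\leq\Lambda\|u-u'\|,\qquad \|\partial F(u)-\partial F(u')\|\leq\Lambda\|u-u'\|.
\end{equation}
The second derivative of a monomial along $e^{\ii ty}u$ has $\ell^{2}$ terms, each containing two entries of $y$. So the remainder $R=F(e^{\ii y}u)-F(u)-\partial F(u)\#y$ satisfies
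\begin{equation}\label{eq:taylor}
\|R\|\leq\Lambda\|y\|^{2},\qquad\|R\|_{1}\leq\Lambda\|y\|_{2}^{2}.
\end{equation}

\begin{defn}
A point $u$ is a \emph{$(\Lambda,\beta)$-solution} of $F$ if $F$ has size at most $\Lambda$, $\|F(u)\|_{2}<\beta$, and $T=\partial F(u)$ satisfies
\[\Tr\big(\bq\,1_{[0,\Lambda^{-2}]}(TT^{*})\big)<\beta.\]
\end{defn}

This notion is stable in two ways.
\begin{enumerate}
\item[(S1)] It is an open condition on the joint law of $u$, the projections and the coefficients, by the Portmanteau theorem. So it passes to good enough microstates. Likewise, a $(\Lambda,\beta)$-solution in $M^{\omega}$ of a system over $P^{\omega}$ \emph{descends} to one in $M$ of a system over $P$: choose representing sequences of contractions and of unitaries, and take a suitable term.
\item[(S2)] If $\|u'-u\|\leq t\leq 1/(2\Lambda^{2})$, then $u'$ is a $(2\Lambda,\beta+\Lambda t)$-solution. This follows from \eqref{eq:lip} and the min-max principle.
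\end{enumerate}

Since the remainder in \eqref{eq:taylor} is small only in $\|\cdot\|_{1}$, we need the following covering estimate.

\begin{lem}\label{lem:L1}
Let $1\leq |J|\leq L\leq1/\sigma$ and $\sigma\leq1/2$. The set of $R\in\bM_{k}(\bC)^{J}$ with $\|R\|_{1}\leq L\sigma^{2}$ and $\|R\|_{2}\leq1$ can be covered by $\exp(CL^{2}\sigma\log(1/\sigma)k^{2})$ sets of diameter $3L^{1/2}\sigma^{3/2}$.
\end{lem}

\begin{proof}
Write $R=R'+R''$, where $R'$ keeps the singular values that are at most $\sigma$. Then $\|R'\|_{2}^{2}\leq L\sigma^{3}$, and each $R_{j}''$ has at most $s=\lfloor L\sigma k\rfloor$ nonzero singular values. So $R_{j}''$ is the product of a $k\times s$ isometry and an $s\times k$ matrix of $\|\cdot\|_{2}$-norm at most $1$. Take a net for the first factor in operator norm and for the second in $\|\cdot\|_{2}$. This covers the possible $R_{j}''$ by $(C/\sigma^{3})^{4sk}$ sets of diameter $\sigma^{3}$. Now take the product over $j$.
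\end{proof}

\begin{prop}\label{prop:entropy}
Let $u$ be a $(\Lambda,\beta)$-solution in $Q$ of a system over $P$ of excess at most $\eta$, where $\Lambda\geq\max(20,1/\eta)$. If $\beta^{1/2}\leq\eps\leq\Lambda^{-10}$, then
\[H_{\eps}(u)\leq H_{\Lambda^{-10}}(u)+C\eta\log(1/\eps).\]
\end{prop}

\begin{proof}
It is enough to show that $H_{\sigma^{5/4}}(u)\leq H_{\sigma}(u)+C\eta\log(1/\sigma)$ for $\eps\leq\sigma\leq\Lambda^{-10}$, because on iteration the logarithms form a geometric progression.

Let $\Omega$ be a subset of a fiber, of diameter at most $\sigma$. By (S1), we may assume that its points are $(\Lambda,\beta)$-solutions of one system $F$ over $\bM_{k}(\bC)$, of excess at most $\eta+\beta$. Fix $U_{0}\in\Omega$ and write each $U\in\Omega$ as $e^{\ii Y}U_{0}$ with $\|Y\|_{2}\leq2\sigma$. View $T=\partial F(U_{0})$ as a real-linear map on self-adjoint tuples. By \eqref{eq:taylor},
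\[\|TY\|_{1}\leq2\Lambda^{1/2}\beta+4\Lambda\sigma^{2}\leq6\Lambda\sigma^{2},\]
and $\|TY\|_{2}\leq 2\Lambda\sigma\leq1$.

Let $E$ be the spectral subspace of $|T|$ for $[0,1/\Lambda]$. Its real dimension is at most $(\eta+2\beta)k^{2}$. Use Lemma \ref{lem:L1} with $L=6\Lambda$, and the volume bound in $E$, to partition $\Omega$ so that on each piece $TY$ varies by at most $8\Lambda^{1/2}\sigma^{3/2}$ and the $E$-component of $Y$ varies by at most $\sigma^{2}$. Then $Y$, and hence $U$, varies by at most $8\Lambda^{3/2}\sigma^{3/2}+\sigma^{2}\leq\sigma^{5/4}/2$. The logarithm of the number of pieces is at most $C(\Lambda^{2}\sigma+\eta+2\beta)\log(1/\sigma)k^{2}$, and $\Lambda^{2}\sigma+2\beta\leq\eta$.
\end{proof}

\section{Solving and imposing equations}

In this section we work in $M^{\omega}$.

\subsection{Solving equations up to small rank}

\begin{prop}\label{prop:rank}
Let $F$ be a system over $M^{\omega}$ of size at most $\Lambda$, where $\Lambda\geq2$. Suppose that $\partial F(u)$ has gap $1/\Lambda$ and $\|F(u)\|\leq\delta\leq\Lambda^{-20}$. Then there is a point $u'$ in $M^{\omega}$ so that $\|u'-u\|\leq\Lambda^{9}\delta$, the Jacobian $\partial F(u')$ has gap $1/(2\Lambda)$, and $\rk F_{j}(u')\leq1/\Lambda$ for all $j$.
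\end{prop}

\begin{proof}
We describe one step. Suppose that $T=\partial F(v)$ has gap $1/(2\Lambda)$ and that $F(v)=r+\rho$, where $r_{j},\rho_{j}$ are self-adjoint in $q_{j}M^{\omega}q_{j}$. Let $Q$ have separable predual and contain $v$, $\rho$ and the data of $F$. Given $k\geq1$, choose a projection $e$ of trace $1/k$ which is free from $Q$, and put $s=ke-1$. Let $a_{j}$ and $b_{j}$ be the square roots of the positive and negative parts of $\rho_{j}$, and put $\xi_{j}=a_{j}\otimes a_{j}-b_{j}\otimes b_{j}$. Then
\begin{equation}\label{eq:trick}
\rho_{j}+\xi_{j}\#s=k(a_{j}ea_{j}-b_{j}eb_{j}),
\end{equation}
which has rank at most $2/k$.

The column $\xi=\bq\xi$ is real and has norm at most $2\Lambda\|\rho\|$. Define
\[y=\big(T^{*}(TT^{*})^{-1}\xi\big)\#s,\]
the inverse being taken under $\bq$. The $y_{i}$ are self-adjoint elements of $p_{i}M^{\omega}p_{i}$, and $T\#y=\xi\#s$. Lemma \ref{lem:free}(ii) gives $\|y\|\leq8k\Lambda^{2}\|\rho\|$. By \eqref{eq:taylor} and \eqref{eq:trick}, we have $F(e^{\ii y}v)=r'+\rho'$ with
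\[\rk(r_{j}'-r_{j})\leq2/k,\qquad\|\rho'\|\leq64k^{2}\Lambda^{5}\|\rho\|^{2}.\]

Start from $v=u$, $r=0$, and use $k=2^{n+2}\Lambda$ at step $n\geq0$. Since $\delta\leq2^{-13}\Lambda^{-7}$, induction gives $\|\rho\|\leq8^{-n}\delta$ at step $n$. The displacements add up to at most $32\Lambda^{3}\delta\sum_{n}4^{-n}\leq\Lambda^{9}\delta$, so by \eqref{eq:lip} the gap never drops below $1/(2\Lambda)$. The points converge in norm to some $u'$. The element $F_{j}(u')$ is the sum of the increments of $r_{j}$, whose ranks add up to at most $1/\Lambda$.
\end{proof}

\subsection{Linear equations in general position}
Let $u=(u_{i})_{i\in I}$ be a point in an algebra $Q\leq M^{\omega}$ with separable predual, let $J$ be a finite set, and let $n\in\bN$. Choose a free Haar family $(w_{jil},w'_{jil})$ over $Q$ in $P^{\omega}$, and set
\begin{equation}\label{eq:L}
L_{j}(X)=\sqrt{2/n}\;\Im\sum_{i\in I}\sum_{l=1}^{n}w_{jil}X_{i}w'_{jil},\qquad j\in J.
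\end{equation}
Put $\tilde u_{i}=u_{i}+1-p_{i}$. The Jacobian of $L$ at $u$ is $G\bp$, where
\[G_{ji}=\frac{1}{\sqrt{2n}}\sum_{l=1}^{n}\big(w_{jil}\otimes\tilde u_{i}w'_{jil}+(\tilde u_{i}w'_{jil})^{*}\otimes w_{jil}^{*}\big).\]

\begin{lem}\label{lem:generic}
Let $\Pi\in\bM_{I}(Q^{e})$ and $\Pi'\in\bM_{J}(Q^{e})$ be projections with $\Tr\Pi\geq\Tr\Pi'+\gamma$, where $\gamma>0$. If $n\geq36(|I|+|J|)^{2}/\gamma^{2}$, then
\[\|\Pi G^{*}\zeta\|\geq\frac{\gamma}{4|I|^{1/2}}\|\zeta\|\quad\text{for all $\zeta$ in the range of $\Pi'$.}\]
\end{lem}

\begin{proof}
Write $G_{ji}=(2n)^{-1/2}\sum_{l=1}^{2n}v_{jil}\otimes v'_{jil}$. Each of the families $(v_{jil})$ and $(v'_{jil})$ is a free Haar family over $Q$. The claim is an operator inequality, so we may let the first tensor factor act on $L^{2}(W^{*}(Q,v))$. Substituting $v_{jil}=a_{jil}+b_{jil}^{*}$ from Lemma \ref{lem:free}(iii) gives $G=\mathbf a+\mathbf b^{*}$.

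Put $\pi_{i}=(\tau\otimes\id)(\Pi_{ii})$. The matrix $\mathbf b^{*}\Pi\mathbf b$ is diagonal, and its $j$th entry is
\[\frac{1}{2n}\sum_{i,l}(1-E_{jil}^{+})\otimes v'_{jil}\pi_{i}(v'_{jil})^{*},\]
with the product taken in the opposite algebra. The terms containing the orthogonal projections $E_{jil}^{+}$ contribute at most $1/(2n)$ in norm. By Lemma \ref{lem:free}(i), the average over $l$ of the conjugates of $\pi_{i}$ is within $2/\sqrt{2n}$ of $\tau(\pi_{i})$. This gives the first of the following inequalities, and the second is obtained in the same way:
\[\mathbf b^{*}\Pi\mathbf b\geq\Tr\Pi-\frac{2|I|+1}{\sqrt{2n}}=:s,\qquad\mathbf a^{*}\Pi'\mathbf a\leq\Tr\Pi'+\frac{2|J|}{\sqrt{2n}}=:t.\]
Hence $\|\Pi G^{*}\zeta\|\geq\|\Pi\mathbf b\zeta\|-\|\mathbf a^{*}\Pi'\zeta\|\geq(\sqrt s-\sqrt t)\|\zeta\|$. Finally, $s-t\geq\gamma/2$ and $s\leq|I|$.
\end{proof}

\subsection{Prescribing the values of long words}
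For a single $S_{k}$, the next lemma is the flow of \cite[Section 3]{OAIF}. We include the argument given there.

\begin{lem}\label{lem:flow}
Let $\bF$ be the free group generated by finitely many free Haar unitaries. Let $S_{1},\dots,S_{r}$ be self-adjoint, and free from each other and from $\bF$. Let $D_{k}\colon\bF\to\bR[\bF]$ be cocycles, so $D_{k}(fg)=D_{k}(f)+fD_{k}(g)$. Then there are unitary representations $f\mapsto f_{t}$ of $\bF$, for $t\in\bR$, with $f_{0}=f$ and
\[\frac{d}{dt}f_{t}=\ii\Big(\sum_{k,g}D_{k}(f)(g)\,g_{t}S_{k}g_{t}^{*}\Big)f_{t}.\]
The joint law of $(f_{t})_{f\in\bF}$ and $S$ does not depend on $t$.
\end{lem}

\begin{proof}
On the generators this is a polynomial differential equation. Its solution is unitary, so it exists for all time, and it is real analytic. The cocycle identity extends the equation to all $f$. Let $\Delta$ be the corresponding derivation of the algebraic free product $\bC[\bF]*\bC\langle S\rangle$, with $\Delta S_{k}=0$. The $n$th derivative at $t=0$ of the trace of a polynomial $\phi$ is $\tau(\Delta^{n}\phi)$. So it suffices to show that $\tau\circ\Delta=0$.

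The elements $S_{k,g}=gS_{k}g^{-1}$ are free. The algebra is spanned by products $\phi f$, with $\phi$ a polynomial in the $S_{k,g}$ and $f\in\bF$. The derivation preserves the label $f$, and $\tau(\phi f)=0$ for $f\neq1$. On a given $\phi$, the derivation $\Delta$ is a finite linear combination of derivations which send one $S_{k,g}$ to $\ii[S_{k',g'},S_{k,g}]$ and annihilate the others. Each of these has trace zero, because conjugating $S_{k,g}$ by $\exp(\ii tS_{k',g'})$ does not change the joint law of the free family.
\end{proof}

Fix integers $d>m\geq1$ and $n\geq144d$. For $1\leq s\leq m$ and $1\leq i\leq d-s$, consider the words
\[W_{i}^{s}(X)=\prod_{j=1}^{n}\prod_{l=1}^{d-s+1}w_{ijl}^{s}X_{l}\]
with unitary coefficients $w_{ijl}^{s}$. Let $f_{ijl}^{s}$ be the initial segment of $W_{i}^{s}(X)$ which ends with $w_{ijl}^{s}$. Then
\[\frac{d}{dt}\Big|_{t=0}W^{s}_{i}(e^{\ii ty}X)=\ii\,(T_{s}(X)\#y)_{i}\,W^{s}_{i}(X),\qquad\text{where }T_{s}(X)_{il}=\sum_{j}f_{ijl}^{s}\otimes(f_{ijl}^{s})^{*}.\]
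Given unitaries $c_{1},\dots,c_{d-m}$, the \emph{word system} has unknowns $X^{s}=(X_{i}^{s})_{i\leq d-s}$ for $0\leq s<m$, and equations
\[\Im\big(W_{i}^{s}(X^{s-1})(X_{i}^{s})^{*}\big),\qquad 1\leq s\leq m,\quad i\leq d-s,\]
where $X^{m}$ stands for $c$. Its excess is $m$ and its size is at most $n^{6}$. Using $m$ layers lets us make the perturbation below an arbitrarily high power of the inverse of the size.

\begin{prop}\label{prop:words}
Let $V_{1},\dots,V_{d}\in\cU(M^{\omega})$ and $\beta>0$. There are unitaries $g_{l},w_{ijl}^{s},c_{i}\in P^{\omega}$ and a point $X$ of the word system in $M^{\omega}$ so that:
\begin{enumerate}[(i)]
\item $\|X_{l}^{0}-g_{l}V_{l}\|\leq2\pi\sqrt d\,(16d/n)^{m/2}$ for all $l$,
\item $\|W^{s}(X^{s-1})-X^{s}\|<\beta$ and $\|T_{s}(X^{s-1})\|\leq2\sqrt{nd}$ for all $s$,
\item the Jacobian of the word system at $X$ has gap $1$.
\end{enumerate}
\end{prop}

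\begin{proof}
Let $(g,w,c)$ be a free Haar family over $W^{*}(V)$ in $P^{\omega}$, and put $U_{l}^{0}=g_{l}V_{l}$. The $U_{l}^{0}$ and $w_{ijl}^{s}$ are free Haar unitaries. Let $\bF$ be the group they generate, and put $U^{s}=W^{s}(U^{s-1})$.

For fixed $s$, the segments $f_{ijl}^{s}$ of $W^{s}(U^{s-1})$ arise from the $w_{ijl}^{s}$ by a triangular substitution, so they are free Haar unitaries. Consider the matrix $J_{s}=(\sum_{j}f_{ijl}^{s})_{il}$ over $\bR[\bF]$. Lemma \ref{lem:free}(iii) gives $J_{s}=\mathbf a+\mathbf b^{*}$ with
\[\mathbf a^{*}\mathbf a\leq n(d-s),\qquad n(d-s+1)-1\leq\mathbf b^{*}\mathbf b\leq nd.\]
It follows that
\begin{equation}\label{eq:fox}
\frac{n}{16d}\leq J_{s}J_{s}^{*}\leq4nd.
\end{equation}

A cocycle $D$ vanishing on the coefficients satisfies $D(U^{s})=J_{s}D(U^{s-1})$. By \eqref{eq:fox}, the operator $J_{m}\cdots J_{1}$ on real $\ell^{2}$-spaces has a right inverse of norm at most $(16d/n)^{m/2}$. Let $\theta>0$. Truncating preimages, we find cocycles $D_{k}\colon\bF\to\bR[\bF]$ for $k\leq d-m$ which vanish on the coefficients and satisfy
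\[\|D_{k}(U_{l}^{0})\|_{2}\leq(16d/n)^{m/2},\qquad\|D_{k}(U_{i}^{m})-\delta_{ik}1\|_{2}<\theta.\]

The unitaries $c_{k}(U_{k}^{m})^{*}$ form a free Haar family over $W^{*}(\bF)$. Write them as $e^{\ii S_{k}}$ using the principal logarithm, so $\|S_{k}\|\leq\pi$ and $\tau(S_{k})=0$. Run the flow of Lemma \ref{lem:flow}, which fixes the coefficients, and let $X^{s}$ be the value of $U^{s}$ at time $1$ for $s<m$. The $g_{t}S_{k}g_{t}^{*}$ are free at every time, so Lemma \ref{lem:free}(i) bounds the speed of $U_{l}^{0}$ and gives (i). It also bounds the derivative of $e^{-\ii tS_{i}}(U_{i}^{m})_{t}$ by $2\pi\sqrt d\,\theta$. Hence $\|W^{m}(X^{m-1})-c\|\leq2\pi\sqrt d\,\theta$, while $W^{s}(X^{s-1})=X^{s}$ for $s<m$.

The representation $f\mapsto f_{1}\otimes f_{1}^{*}$ has the regular character, so \eqref{eq:fox} holds for $T_{s}=T_{s}(X^{s-1})$. This proves (ii) for small $\theta$. Up to an error which tends to $0$ in norm with $\theta$, the Jacobian of the word system is
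\[(y^{s})_{0\leq s<m}\mapsto(T_{s}\#y^{s-1}-y^{s})_{1\leq s\leq m},\qquad y^{m}=0.\]
This differs by a contraction from $\bigoplus_{s}T_{s}$, which has gap $3$. This proves (iii).
\end{proof}

We will apply Proposition \ref{prop:words} to $pPp\leq pMp$. Viewed as a system over $P^{\omega}$, the word system then has excess $m\tau(p)^{2}$.

\section{Proof of the main theorem}

\subsection{Reducing the excess}
It is essential in the next statement that $C_{0}$ depends on neither $A$ nor $m$.

\begin{prop}\label{prop:step}
There is an integer $C_{0}\geq2$ with the following property. Let $A,m\in\bN$, $0<\eta\leq1$ and $\Lambda\geq\max(1000Am,1/\eta)$. Let $u$ be a $(\Lambda,\Lambda^{-C_{0}m})$-solution in $M$ of a system $F$ over $P$ of excess at most $\eta$. Then for every $\beta'>0$ there are a system $F'$ over $P$ and a $(\Lambda^{C_{0}},\beta')$-solution $u'$ of $F'$ in $M$ so that:
\begin{itemize}
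\item $F'$ has excess at most $\eta/A$,
\item the unknowns of $F'$ are those of $F$, together with new ones of total dimension at most $2m\eta$,
\item $\|u_{i}'-u_{i}\|\leq\Lambda^{-m}$ for each unknown $X_{i}$ of $F$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\kappa=\eta/(4A)\geq\Lambda^{-2}$, $d=8Am$ and $\beta=\Lambda^{-C_{0}m}$. We will take $C_{0}\geq3$, so that $\beta\leq\kappa/4$. No other exponent below depends on $C_{0}$, $A$ or $m$. Until the last step we work in $M^{\omega}$, and each free Haar family is chosen over all the data that precede it.

\emph{Step 1: creating a gap.} Let $T=\partial F(u)$ and $\Pi'=\bq1_{[0,\Lambda^{-2}]}(TT^{*})$, so $\Tr\Pi'<\beta$. Comparing the left and right supports of $T$ shows that $F$ has excess at least $-\beta$. Add an unknown $X_{0}$ whose projection $p_{0}\in P$ has $\tau(p_{0})^{2}=\kappa$. Take $L$ as in \eqref{eq:L} in this one unknown, with the least $n$ allowed by Lemma \ref{lem:generic} for $\gamma=\kappa/2$. Set
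\[F_{j}^{1}=F_{j}+q_{j}\big(L_{j}(X_{0})-L_{j}(p_{0})\big)q_{j},\qquad v=(u,p_{0}).\]
Then $F^{1}(v)=F(u)$, and the Jacobian of $F^{1}$ at $v$ is $T_{1}=(T,\ \bq G\Pi)$, where $\Pi=p_{0}\otimes p_{0}$.

For $\zeta=\bq\zeta$ we have $\|(1-\Pi')\zeta\|\leq\Lambda\|T^{*}\zeta\|$, and Lemma \ref{lem:generic} gives
\[\frac{\kappa}{8}\|\Pi'\zeta\|\leq\|\Pi G^{*}\zeta\|+\|G\|\,\|(1-\Pi')\zeta\|.\]
Since $n$ and $\|G\|$ are at most $\Lambda^{C}$, the system $F^{1}$ has size at most $\Lambda^{C}$, and $T_{1}$ has gap $\Lambda^{-C}$. The excess $\eta_{1}$ of $F^{1}$ lies in $[3\kappa/4,5\eta/4]$.

\emph{Step 2: coordinates on the kernel.} The kernel projection $\Pi_{1}=\bp-T_{1}^{*}(T_{1}T_{1}^{*})^{-1}T_{1}$ has trace $\eta_{1}$, where $\bp$ now refers to $F^{1}$. Choose a projection $p\in P$ with $d\tau(p)^{2}=\eta_{1}-\kappa/2$. Take $(L_{l}')_{l\leq d}$ as in \eqref{eq:L} in all the unknowns of $F^{1}$, again with the least $n$ for $\gamma=\kappa/2$. Let $\Phi_{l}=\lambda pL_{l}'p$, where $\lambda\in[\Lambda^{-C},1]$ is small enough that $\Phi_{l}$ takes contractive values.

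Apply Lemma \ref{lem:generic} to $\Pi_{1}$ and $\bigoplus_{l\leq d}p\otimes p$. Since $\Pi_{1}T_{1}^{*}=0$, it gives
\[\|\zeta'\|\leq\Lambda^{C}\|T_{1}^{*}\zeta+\partial\Phi(v)^{*}\zeta'\|\]
for $\zeta,\zeta'$ in the ranges of $\bq$ and $\bigoplus_{l} p\otimes p$. The gap of $T_{1}$ then bounds $\|\zeta\|$ in the same way. So there is an absolute integer $\alpha\geq5$ such that the Jacobian of $(F^{1},\Phi)$ at $v$ has gap $\Lambda^{-\alpha}$, and such that this system has size at most $\Lambda^{\alpha}$ even after a constant of norm at most $\Lambda$ is added to each equation.

\emph{Step 3: imposing the word system.} Put $\delta=\Lambda^{-20\alpha-m}$ and $V_{l}=(p-\Phi_{l}(v)^{2})^{1/2}+\ii\Phi_{l}(v)$. Apply Proposition \ref{prop:words} in $pM^{\omega}p$ with $n=\lceil\Lambda^{40\alpha+5}\rceil$. We get a point $X$ with $\|X_{l}^{0}-g_{l}V_{l}\|\leq\delta$, at which the word system has gap $1$ and a value of $\|\cdot\|_{2}$-norm less than $\beta'$. Define
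\[F_{l}^{2}=\Phi_{l}-\Im(g_{l}^{*}X_{l}^{0}),\qquad l\leq d.\]
At $(v,X)$ these expressions have norm at most $\delta$.

\emph{Step 4: restoring the equations.} Freeze $X$, and regard $(F^{1},F^{2})$ as a system over $M^{\omega}$ in the unknowns of $F^{1}$. Let $r_{j}$ be the spectral part of $F_{j}(u)$ outside $[-\delta,\delta]$. If $C_{0}\geq22\alpha$, then $\rk r_{j}\leq\beta^{2}/\delta^{2}\leq\Lambda^{-\alpha}$. Apply Proposition \ref{prop:rank} to $(F^{1}-r,F^{2})$, with $\Lambda^{\alpha}$ in place of $\Lambda$. We get $v'$ with $\|v'-v\|\leq\Lambda^{9\alpha}\delta\leq\Lambda^{-m}$. At $v'$ the Jacobian has gap $\Lambda^{-\alpha}/2$, and every entry of $(F^{1},F^{2})$ has rank at most $2\Lambda^{-\alpha}$ and norm at most $\Lambda^{\alpha}$.

\emph{Step 5: absorbing the remainders.} Let $K=\lfloor\Lambda^{\alpha}/2\rfloor$, and fix matrix units $(e_{st})_{s,t\leq K}$ in $P$ with $\sum e_{ss}=1$. Let $\rho=q\rho q$ be the value at $(v',X)$ of one of the equations $F_{j}^{1},F_{l}^{2}$, with $q$ the projection of that equation. Choose a partial isometry $b$ with $b^{*}b=e_{11}$ and $\rho bb^{*}=\rho$, and put $a=\Lambda^{-\alpha}\rho b$. Then
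\[\rho=\Lambda^{\alpha}\Re\Big(q\sum_{s,t}e_{s1}(e_{1s}a)(e_{1t}b)^{*}e_{1t}\,q\Big).\]
Each of the contractions $e_{1s}a$, $e_{1t}b$ is the average of two unitaries of $e_{11}M^{\omega}e_{11}$. Introduce these $4K$ unitaries as new unknowns, and subtract the resulting expression from the equation. The equation now holds exactly. There are at most $2\Lambda$ such equations, so the dimension added is at most $8\Lambda/K\leq\kappa$.

\emph{Step 6: conclusion.} Let $F'$ consist of the equations from Step 5 and the word system, with $X$ again among the unknowns. Its coefficients lie in $P^{\omega}$, and its size is at most $\Lambda^{C}$. Its excess is at most
\[\eta_{1}-d\tau(p)^{2}+m\tau(p)^{2}+\kappa\leq\kappa/2+\kappa+\kappa\leq\eta/A.\]
The new unknowns have total dimension at most $2\kappa+m\eta_{1}\leq2m\eta$.

The word system involves only $X$. So, after we discard the columns added in Step 5, the Jacobian of $F'$ is block triangular. Its diagonal blocks have gaps $\Lambda^{-\alpha}/2$ and $1$, and its norm is at most $\Lambda^{C}$. Therefore it has gap $\Lambda^{-C}$. Choose $C_{0}$ larger than $22\alpha$ and than these exponents. Our point is then a $(\Lambda^{C_{0}},\beta')$-solution in $M^{\omega}$, and it descends to $M$ by (S1). To keep the norm estimate, write $v_{i}'=e^{\ii y_{i}}u_{i}$ with the principal logarithm, and lift $y_{i}$ without increasing its norm.
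\end{proof}

\subsection{Construction of the subfactors}

\begin{prop}\label{prop:limit}
There are absolute constants $C_{1}\geq30$ and $C_{2}$ with the following property. Let $0<\eta\leq1$ and $\Lambda\geq\max(C_{2},1/\eta)$. Let $u$ be a $(\Lambda,\Lambda^{-C_{1}})$-solution in $M$ of a system over $P$ of excess at most $\eta$. Then there are a subfactor $P\leq N\leq M$ and a point $u'$ in $N$ so that $\|u'-u\|\leq\Lambda^{-30}$ and
\[h(N:Q)\leq h(P:Q)+H_{\Lambda^{-11}}(u'|P:Q)+C_{1}\eta\log\Lambda\quad\text{for all }Q\geq N.\]
\end{prop}

\begin{proof}
Take $m=30C_{0}$, $A=2C_{0}$, $C_{2}=1000Am$ and $C_{1}\geq C_{0}m$. Set
\[\Lambda_{j}=\Lambda^{C_{0}^{j}},\qquad\eta_{j}=A^{-j}\eta,\qquad\sigma_{j}=\Lambda_{j}^{-11}.\]
Then $\Lambda_{j}\geq1/\eta_{j}$ for all $j$. Iterating Proposition \ref{prop:step}, we get systems $F^{(j)}$ of excess at most $\eta_{j}$, with increasing sets $I_{j}$ of unknowns, and $(\Lambda_{j},\Lambda_{j}^{-C_{0}m})$-solutions $u^{(j)}$, where $u^{(0)}=u$.

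The values of each unknown converge in norm. Let $v^{(j)}$ be the tuple of limits indexed by $I_{j}$, so that $\|v^{(j)}-u^{(j)}\|\leq2\Lambda_{j}^{-m}$. Put $u'=v^{(0)}$, and let $N$ be generated by $P$ and all the $v^{(j)}$.

By (S2), $v^{(j)}$ is a $(2\Lambda_{j},3\Lambda_{j}^{1-m})$-solution of $F^{(j)}$. Our choices give $3\Lambda_{j}^{1-m}\leq(\sigma_{j+1}/2)^{2}$ and $\sigma_{j}\leq(2\Lambda_{j})^{-10}$. So Proposition \ref{prop:entropy} yields
\[H_{\sigma_{j+1}/2}(v^{(j)})\leq H_{\sigma_{j}}(v^{(j)})+C\eta_{j}\log\Lambda_{j+1}.\]
The unknowns in $I_{j+1}\setminus I_{j}$ have total dimension at most $2m\eta_{j}$, and their microstates form a set of diameter at most $2\Lambda_{j+1}^{1/2}$. By the volume bound,
\[H_{\sigma_{j+1}}(v^{(j+1)})\leq H_{\sigma_{j}}(v^{(j)})+C\eta_{j}\log\Lambda_{j+1}.\]
Since $\eta_{j}\log\Lambda_{j+1}=C_{0}2^{-j}\eta\log\Lambda$, the errors add up to at most $C\eta\log\Lambda$. Every $H_{\eps}(v^{(i)})$ is bounded by some $H_{\sigma_{j}}(v^{(j)})$. Now apply Lemma \ref{lem:chain}, and enlarge $C_{1}$ if necessary.
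\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steps}]
(i): Let $x\in M$ be a contraction, let $K$ be large, and fix matrix units $(e_{st})_{s,t\leq K}$ in $P$ with $\sum e_{ss}=1$. Any $u\in\cU(e_{11}Me_{11})$ solves the system with one unknown and no equations, which has excess $K^{-2}$. Apply Proposition \ref{prop:limit} with $\Lambda=K^{2}$, and estimate $H_{\Lambda^{-11}}(u')$ by the volume bound. We get $N\geq P$ which contains $u$ up to $K^{-60}$ and satisfies
\[h(N:Q)\leq h(P:Q)+CK^{-2}\log K\quad\text{for all }Q\geq N.\]
The last term is at most $\kappa$ once $K$ is large.

Each $e_{1s}xe_{t1}$ is the average of two unitaries of $e_{11}Me_{11}$. Treat these $2K^{2}$ unitaries one at a time, each time using the subfactor just obtained in place of $P$. This gives a finite chain with steps at most $\kappa$, whose last term contains $x$ up to $K^{-58}$. Continue in this way along a $\|\cdot\|_{2}$-dense sequence of contractions, letting $K\to\infty$.

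(ii): We may assume that $M$ is Connes embeddable. Apply (i) with $P$ hyperfinite and $\kappa=1$. This gives a chain $\mathcal C_{1}$ along which $h(\,\cdot:M)$ increases from $0$ towards $h(M)$ in steps of at most $1$.

Given $\mathcal C_{n}$, apply (i) to each pair $N\leq N'$ of consecutive members, with $\kappa=1/(n+1)$ and $Q=M$. The entropies of the resulting subfactors converge to $h(N':M)$, which is finite. So by inserting finitely many of them between $N$ and $N'$, we obtain a chain $\mathcal C_{n+1}$ with steps of at most $1/(n+1)$.

The values of $h(\,\cdot:M)$ on the chain $\bigcup_{n}\mathcal C_{n}$ include $0$ and are dense in $[0,h(M))$. Let $M_{t}$ be generated by the members whose value is at most $t$. Continuity along chains gives $h(M_{t}:M)=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:steps}(i) with $P$ hyperfinite. Taking $Q=N_{j}$ gives $h(N_{j})\leq j\kappa$.
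\end{proof}

\section{Relations to free entropy dimension}

\subsection{Approximation at the optimal rate}
The layers of the word system allow us to approximate a tuple up to $\eps$ while recording almost nothing about it below that scale.

\begin{prop}\label{prop:sharp}
For $r\in\bN$ and $\kappa>0$ there is an $\eps_{0}>0$, independent of $P\leq M$, with the following property. If $x$ is an $r$-tuple of self-adjoint contractions in $M$ and $\eps<\eps_{0}$, then there are $P\leq N\leq M$ and a self-adjoint tuple $x'$ in $N$ so that $\|x'-x\|\leq\eps$ and
\[h(N:Q)\leq h(P:Q)+H_{\eps}(x'|P:Q)+\kappa\log(1/\eps)\quad\text{for all }Q\geq N.\]
\end{prop}

\begin{proof}
Fix $m,K\in\bN$ with $\eta:=m/K^{2}\leq1$, and put $d=2rK^{2}$. Constants in $O(\cdot)$ depend only on $r,m,K$. Let $n$ be the least integer with $n^{-m/2}\leq c\eps$, where $c=c(r,m,K)>0$ is small. Then $\log n=(2/m)\log(1/\eps)+O(1)$, and we assume that $n$ is large. Put $\Lambda=n^{6}$, $\Lambda_{*}=n^{7m}$ and $\beta=\Lambda_{*}^{-C_{1}}$.

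Fix matrix units $(e_{st})_{s,t\leq K}$ in $P$ with $\sum e_{ss}=1$, and let $e=e_{11}$. Let $a_{1}(x),\dots,a_{d}(x)\in eMe$ be the real and imaginary parts of the elements $e_{1s}x_{i}e_{t1}$, and put $V_{l}=\exp(\ii a_{l}(x))\in\cU(eMe)$. Apply Proposition \ref{prop:words} in this corner and descend to $M$ as before, lifting the coefficients to unitaries of $ePe$. We get a $(\Lambda,\beta)$-solution $X$ of a word system of excess $\eta$, with $\|X_{l}^{0}-g_{l}V_{l}\|=O(c\eps)$ and
\[\|W^{s}(X^{s-1})-X^{s}\|_{2}<\beta,\qquad\Tr1_{[3\sqrt{nd},\infty)}(|T_{s}(X^{s-1})|)<\beta.\]

Apply Proposition \ref{prop:limit} with $\Lambda_{*}$ in place of $\Lambda$. It gives $N$ and a point within $\Lambda_{*}^{-30}$ of $X$, which from now on we call $X$. By (S2) and \eqref{eq:lip}, this point is a $(2\Lambda,\Lambda_{*}^{-28})$-solution, and
\begin{equation}\label{eq:layers}
\|W^{s}(X^{s-1})-X^{s}\|_{2}<\Lambda_{*}^{-28},\qquad\Tr1_{[4\sqrt{nd},\infty)}(|T_{s}(X^{s-1})|)<\beta.
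\end{equation}
Put $\sigma=(2\Lambda)^{-10}$. Propositions \ref{prop:limit} and \ref{prop:entropy} give
\begin{equation}\label{eq:sharp1}
h(N:Q)\leq h(P:Q)+H_{\sigma}(X)+C\eta m\log n.
\end{equation}

Since $\|V_{l}-e\|<0.96$, the logarithm series is Lipschitz in norm near $V_{l}$. So $-\ii\log(g_{l}^{*}X_{l}^{0})\in N$ is within $O(c\eps)$ of $a_{l}(x)$. Reassembling these entries and taking real parts gives a self-adjoint tuple $x'$ in $N$, with $\|x'-x\|\leq\eps$ if $c$ is small.

Next we show that the bottom layer controls the others. Let $\sigma_{s}=(\sigma/m)(20\sqrt{nd})^{s-m+1}$ for $0\leq s<m$, and note that $\Lambda_{*}^{-28}\leq\sigma_{0}^{2}$. Consider a subset of a fiber on which the layer $U^{s-1}$ varies by at most $\theta=\sigma_{s-1}$. Fix a point $U_{0}$ in it, and write $U^{s-1}=e^{\ii Y}U_{0}^{s-1}$ with $\|Y\|_{2}\leq2\theta$. By \eqref{eq:layers} and the estimate behind \eqref{eq:taylor},
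\[U^{s}-U_{0}^{s}=\ii\,\big(T_{s}(U_{0}^{s-1})\#Y\big)W^{s}(U_{0}^{s-1})+R,\qquad\|R\|_{1}\leq6\Lambda\theta^{2},\quad\|R\|_{2}\leq1.\]
Partition the subset by applying Lemma \ref{lem:L1} to $R$, and by locating up to $\theta^{2}$ the component of $Y$ in the spectral subspace of $|T_{s}|$ for $[4\sqrt{nd},\infty)$. That subspace has dimension at most $\beta k^{2}$, so for large $n$ there are at most $\exp(k^{2})$ pieces. On each piece, $U^{s}$ varies by at most
\[16\sqrt{nd}\,\theta+\Lambda\theta^{2}+8\Lambda^{1/2}\theta^{3/2}<\sigma_{s}.\]
Doing this for $s=1,\dots,m-1$ shows that $H_{\sigma}(X)\leq H_{\sigma_{0}}(X^{0})+m$.

Finally, $X_{l}^{0}$ is within $O(\eps)$ of $g_{l}\exp(\ii a_{l}(x'))$, which is a $\|\cdot\|_{2}$-Lipschitz function of $x'$ with coefficients in $P$. Hence $H_{O(\eps)}(X^{0})\leq H_{\eps}(x')$. The tuple $X^{0}$ has dimension $2r$, and $\eps/\sigma_{0}=O(n^{60})$. So the volume bound gives
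\[H_{\sigma_{0}}(X^{0})\leq H_{\eps}(x')+120r\log n+O(1).\]
Substituting in \eqref{eq:sharp1}, we find
\[h(N:Q)\leq h(P:Q)+H_{\eps}(x')+C\Big(\frac{r}{m}+\frac{m}{K^{2}}\Big)\log(1/\eps)+O(1).\]
Choose $m$ large, then $K$ large, then $\eps_{0}$ small.
\end{proof}

\subsection{Proof of the formula for $\delta_{0}$}
It remains to choose $P$ so that conditioning on it removes the one dimension which comes from unitary conjugation. Note that a self-adjoint element of finite spectrum can be conjugated into any subfactor of type $\II$. By Theorem \ref{thm:popa}, it therefore lies in an irreducible hyperfinite subfactor.

\begin{lem}\label{lem:gauge}
Suppose that $W^{*}(x)$ is diffuse, and let $\kappa>0$. For each $\eps\in(0,1)$ there is an irreducible hyperfinite $P\leq M$ with
\[H_{\eps}(x|P:M)\leq H_{\eps/3}(x|\bC:M)-(1-2\kappa)\log(1/\eps)+O(1),\]
where $O(1)$ does not depend on $\eps$.
\end{lem}

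\begin{proof}
Approximate a diffuse self-adjoint element of $W^{*}(x)$ by polynomials. This gives a self-adjoint polynomial $f$ and a $\gamma>0$ so that the spectral measure $\mu$ of $f(x)$ has $(\mu\otimes\mu)\{|s-t|\leq\gamma\}<\kappa$. Choose $P$ containing an element within $\eps$ of $f(x)$. Let $L$ be $8$ plus a $\|\cdot\|_{2}$-Lipschitz constant for $f$ on tuples of contractions.

Let $\Omega$ be a nonempty fiber for $H_{\eps}(x|P:M)$, fix $X_{0}\in\Omega$, and put $A=f(X_{0})$. For small $\cO$, we have $\|f(X)-A\|_{2}\leq4\eps$ for all $X\in\Omega$, and fewer than $\kappa k^{2}$ ordered pairs of eigenvalues of $A$ are within $\gamma$ of each other. In an eigenbasis of $A$ we see that
\[\Sigma=\{V\in\cU(k):\|[V,A]\|_{2}\leq L\eps\}\]
lies within $L\eps/\gamma$ of a subspace of real dimension at most $2\kappa k^{2}$. By the volume bound and Szarek's estimate, $\Sigma$ has Haar measure at most $e^{O(k^{2})}\eps^{(1-2\kappa)k^{2}}$. A maximal family $(V_{j})$ with $V_{i}^{*}V_{j}\notin\Sigma$ for $i\neq j$ has at least the reciprocal number of elements.

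Let $(X_{l})$ be a maximal subset of $\Omega$ with distances greater than $\eps/2$. It has at least $K_{\eps}(\Omega)$ elements. The microstates $V_{j}X_{l}V_{j}^{*}$ have distances greater than $\eps/2$. This is clear for equal $j$, and for distinct $j$ it follows by applying $f$ and using the choice of $L$. No set of diameter $\eps/3$ contains two of them, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
(i): Choose an irreducible hyperfinite $P$ which contains $x_{1}$ up to $\eps$, and apply Proposition \ref{prop:sharp} with $Q=N$. On a fiber, the microstates for $x_{1}'$ vary by $O(\eps)$. So the volume bound gives $H_{\eps}(x'|P:N)\leq(r-1)\log(1/\eps)+O(1)$, with constants depending only on $r$. Since $h(P:N)\leq0$ and $\kappa$ is arbitrary, (i) follows.

(ii): We may assume that $M$ is Connes embeddable. Suppose that $N$ contains each $x_{i}$ up to $\eps$ in $\|\cdot\|_{2}$. Cover the microstates for $E_{N}(x)$ up to conjugation, and then conjugate by an operator norm $\eps$-net of $\cU(k)$. This gives
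\[H_{O(\eps)}(x|\bC:M)\leq h(N:M)+\log(C/\eps),\]
with constants depending only on $r$. So the inequality $\leq$ holds in the formula, for either norm.

Conversely, take $P$ from Lemma \ref{lem:gauge}, and $N,x'$ from Proposition \ref{prop:sharp}. By the volume bound,
\[H_{\eps}(x'|P:M)\leq H_{O(\eps)}(x'|P:M)+O(1)\leq H_{\eps}(x|P:M)+O(1).\]
Hence, for small $\eps$,
\[\mathcal R_{x}(\eps)\leq h(N:M)\leq H_{\eps/3}(x|\bC:M)-(1-3\kappa)\log(1/\eps)+O(1).\]
Divide by $\log(1/\eps)$, and let $\eps\to0$ and then $\kappa\to0$.
\end{proof}

\end{document}
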